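\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dg}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{The scattered polynomials of $\F_{q^n}[X]$ for $n$ odd and $q\ge 13$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the scattered polynomials over $\F_{q^n}$ for every odd $n$ and every prime power $q\ge13$, in any characteristic. Each of them is equivalent to a monomial or to a Lunardon--Polverino binomial. The bound on $q$ does not depend on $n$, so over a fixed field such as $\F_{13}$ or $\F_{16}$ all odd degrees are settled at once. In place of the Lang--Weil estimates, we prove an existence theorem for zeros of polynomials whose exponents have $q$-adic digits at most two, which holds uniformly in $n$. The corresponding MRD-codes and linear sets of $\mathrm{PG}(1,q^n)$ are classified as a consequence.
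\end{abstract}

\section{Introduction, preliminaries and notations}

A polynomial $f=\sum_{i=0}^{n-1}a_iX^{q^i}\in\F_{q^n}[X]$ is \emph{scattered} if $f(x)/x=f(y)/y$, with $x,y\in\F_{q^n}^*$, implies $x/y\in\F_q$. An $n$-dimensional $\F_q$-subspace $U$ of $\F_{q^n}^2$ is \emph{maximum scattered} if it meets every one-dimensional $\F_{q^n}$-subspace in dimension at most one \cite{BL}. Up to $\mathrm{GL}(2,q^n)$, these subspaces are the graphs $U_f=\{(x,f(x)):x\in\F_{q^n}\}$ of the scattered polynomials. Sheekey \cite{Sh} showed that they correspond to the maximum rank distance (MRD) codes $\langle X,f\rangle_{\F_{q^n}}$. The main known examples are the following; see \cite{survey} for a survey.
\begin{enumerate}
\item The monomials $X^{q^s}$ with $\gcd(s,n)=1$, of \emph{pseudoregulus type} \cite{BL}.
\item The \emph{Lunardon--Polverino} (LP) binomials $\delta X^{q^s}+X^{q^{n-s}}$ with $n\ge4$, $\gcd(s,n)=1$ and $\mathrm N_{q^n/q}(\delta)\notin\{0,1\}$ \cite{LP,Sh}. When the norm is $1$ the binomial is not scattered \cite{Za}.
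\item Further binomials for $n=6,8$ \cite{CMPZ}.
\item Trinomials for $n=6$, with $q$ odd \cite{CMZ} or even \cite{BLMT}.
\item Quadrinomials for $n$ even; see \cite{GGLT} and its references.
\end{enumerate}
Outside (a) and (b), all these examples have even $n$. The classification is known for $n\le4$ \cite{CZ}, for $n=5$ \cite{LLZ,LPe}, and for $q=2$ \cite{Pa}.

Our starting point is the method of Bartoli, Longobardi, Marino and Timpanella \cite{BLMT}. They express scatteredness through Dickson determinants, treat the conjugates $X^{q^i}$ as independent variables, and obtain rational points from a Lang--Weil estimate. For $n=6$ their estimate already requires $q>6\cdot216^{13/3}$. The degrees of the relevant varieties grow with $n$, so for a fixed $q$ such estimates reach only finitely many $n$. The theory of exceptional scattered polynomials \cite{BZ,BGZ} does let $n$ grow, but it keeps $f$ fixed. Our main result restricts neither $f$ nor the size of $n$.

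\begin{theorem}\label{main}
Let $q\ge13$ be a prime power and let $n\ge3$ be odd. Every maximum scattered $\F_q$-subspace of $\F_{q^n}^2$ is $\mathrm{GL}(2,q^n)$-equivalent to $U_f$ for some $f$ in family {\rm(a)} or {\rm(b)}.
\end{theorem}

The theorem does not cover even $n$, nor $q\in\{3,4,5,7,8,9,11\}$.

Let $K$ be the algebraic closure of $\F_q$. A \emph{form} is a polynomial over $K$ that is homogeneous in each of several pairs of variables. Each pair is viewed as one variable in $\PP^1$ and is usually written in an affine coordinate. A form is \emph{multilinear} if it has degree one in every variable it involves. The factors of such a form involve disjoint sets of variables. Hence an irreducible multilinear form stays absolutely irreducible when some of its variables are given algebraically independent values. Generic points have coordinates in an algebraically closed extension of $K$.

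Indices are read modulo $n$. Put
\[
\sigma(\lambda_0,\dots,\lambda_{n-1})=(\lambda_{n-1}^q,\lambda_0^q,\dots,\lambda_{n-2}^q).
\]
The fixed points of $\sigma$ in $(\PP^1)^n$ are the points $\xi^*=(\xi,\xi^q,\dots,\xi^{q^{n-1}})$ with $\xi\in\PP^1(\F_{q^n})$. We call them \emph{rational}. For a form $P$, define the form $\sigma P$ by $(\sigma P)(\sigma\lambda)=P(\lambda)^q$. We call $P$ \emph{cyclic} if $\sigma P$ is proportional to $P$. The following result replaces the Lang--Weil estimate.

\begin{theorem}\label{zeros}
Let $q\ge13$ and $n\ge2$. Let $P(\lambda_0,\dots,\lambda_{n-1})$ be an irreducible cyclic form of degree two in each variable. Then $P$ has a rational zero $\lambda$ such that $P(\,\cdot\,,\lambda_1,\dots,\lambda_{n-1})$ is not identically zero.
\end{theorem}

Section \ref{s2} proves Theorem \ref{zeros} by an argument in the spirit of R\'edei's lacunary polynomials \cite{Re}. In Section \ref{s3} we attach a determinant to a scattered subspace and show that it must factor. This follows the strategy that Menichetti \cite{Me} used for division algebras over large fields. In Section \ref{s4} we show that each factor involves only two variables. In Section \ref{s5} we recover the subspace from its determinant. Section \ref{s6} gives the consequences for codes and linear sets.

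\section{Rational zeros of forms of degree two}\label{s2}

Let $\Phi(x,y;\mu_1,\dots,\mu_{k-1})$ be a nonzero form of degree two in each variable, and let $Z$ be an indeterminate. By the \emph{chain} we mean the substitution
\[
x_0=Z,\qquad \mu_i=Z^{q^i},\qquad y_0=Z^{q^k}.
\]
By uniqueness of $q$-adic expansions,
\begin{equation}\label{digits}
\text{a nonzero form of degree less than $q$ in each variable is nonzero on the chain.}
\end{equation}
We write $\Phi_Z(x,y)$ for $\Phi$ with only the $\mu_i$ substituted.

At a place $v$ of a finite extension of $K(Z)$, we represent points of $\PP^1$ by integral vectors with nonzero reduction. This applies in particular to $x_0$, $y_0$ and the $\mu_i$. We evaluate forms at these vectors, and put $d(P,P')=v(P\wedge P')$.

\begin{lemma}\label{split}
Let $q\ge7$. Let $L$ be a finite extension of $K(Z)$ containing the roots $y_1,y_2$ of $\Phi_Z(x_0,\cdot)$ and the roots $x_1,x_2$ of $\Phi_Z(\cdot,y_0)$, and assume $y_1\ne y_2$. Suppose that at every place $v$ of $L$
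\begin{equation}\label{ineq}
v\bigl(\Phi_Z(x_0,y_0)\bigr)\ge d(x_j,x_0)+d(y_j,y_0)\qquad(j=1,2).
\end{equation}
Then $\Phi_Z$ is a product of two bilinear forms over $L$. One vanishes at $(x_1,y_0)$ and $(x_0,y_2)$, and the other at $(x_2,y_0)$ and $(x_0,y_1)$.
\end{lemma}

\begin{proof}
Embed $\PP^1\times\PP^1$ in $\PP^3$ by $z_{ij}=x^iy^j$ with $i,j\in\{0,1\}$. The quadratic forms in the $z_{ij}$ that restrict to $\Phi_Z$ differ by multiples of $z_{00}z_{11}-z_{10}z_{01}$. Since $\Phi_Z(x_0,y_0)\ne0$, exactly one of them vanishes on the line joining $(x_1,y_0)$ and $(x_0,y_2)$. Call it $Q$.

Fix a place $v$, and move $x_0$ and $y_0$ to $0$ by changes of coordinates that are invertible over the valuation ring. Write
\[
\Phi_Z(x,0)=f(1-u_1x)(1-u_2x),\qquad \Phi_Z(0,y)=f(1-t_1y)(1-t_2y).
\]
The restriction of $Q$ to the plane $z_{11}=0$ is then
\begin{equation}\label{conic}
f\,(z_{00}-u_1z_{10}-t_2z_{01})(z_{00}-u_2z_{10}-t_1z_{01}).
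\end{equation}
Its coefficient of $z_{10}z_{01}$ is $f(u_1t_1+u_2t_2)$, which is integral by \eqref{ineq}. Hence all coefficients of $Q$ are integral at $v$. In the original affine coordinates this says that they are integral over $K[Z]$, and that they have absolute value at most $|Z|^H$ at the infinite places, where $H=2(q+\dots+q^{k-1})$.

Let $\mathcal E(\xi,\eta)$ be the discriminant (halved, so that it is meaningful in characteristic two) of the conic cut on $Q=0$ by the plane $(x-\xi)(y-\eta)=0$. It is the value of the adjugate quadratic form of $Q$ at that plane. So $\mathcal E$ has degree two in $\xi$ and in $\eta$, and its coefficients are cubic in those of $Q$. Write
\[
\mathcal E(x_0,\eta)=\varepsilon_0+\varepsilon_1\eta+\varepsilon_2\eta^2.
\]
The $\varepsilon_j$ are integral over $K[Z]$ and are bounded by $|Z|^{3H+2}$ at infinity. As $q\ge7$, we have $3H+2<q^k$. Suppose that some $\varepsilon_j$ is nonzero, and take the largest such $j$. By the product formula, $|\varepsilon_j|\ge1$ at some infinite place. At that place $\varepsilon_jy_0^j$ is strictly larger than the other terms of $\mathcal E(x_0,y_0)$. But $\mathcal E(x_0,y_0)=0$ by \eqref{conic}. Therefore $\mathcal E(x_0,\eta)=0$ identically.

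Now choose coordinates over $L$ with $x_0=0$, $y_1=0$ and $y_2=\infty$. After scaling, $\Phi_Z=y+b(y)x+c(y)x^2$, where $b=b_0+b_1y+b_2y^2$. Let $r$ be the coefficient of $z_{10}z_{01}$ in $Q$, and put $\rho(y)=r+b_2y$. On the plane $z_{11}=\eta z_{10}$, with $z'=z_{01}-\eta z_{00}$, the form $Q$ becomes
\[
\eta z_{00}^2+z_{00}z'+b(\eta)z_{00}z_{10}+c(\eta)z_{10}^2+\rho(\eta)z_{10}z'.
\]
This conic is degenerate for all $\eta$, which means $c=\rho\,(b-y\rho)$. Hence
\[
\Phi_Z=(1+\rho x)\bigl(y+(b-y\rho)x\bigr),
\]
and both factors are bilinear. Comparing coefficients of $z_{10}z_{01}$ shows that $Q$ is the product of the two corresponding linear forms. The last assertion now follows from \eqref{conic}.
\end{proof}

The next lemma removes the chain. It is the only place where $q\ge13$ is needed.

\begin{lemma}\label{lift}
Let $q\ge13$. If $\Phi_Z$ is a product of two bilinear forms over an extension of $K(Z)$, then $\Phi$ is reducible over the algebraic closure of $K(\mu)$.
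\end{lemma}

\begin{proof}
We give equations of degree at most six in the coefficients $a_{ij}$ of $x^iy^j$ which hold for every product of two bilinear forms and which imply reducibility. These equations have degree at most $12$ in each $\mu_i$, so the lemma follows from \eqref{digits}.

Let $q$ be odd, and let $\Delta(y)$ be the discriminant with respect to $x$. Write $\Delta(y+\epsilon)=\sum_{j\le4}\delta_j(y)\epsilon^j$. We take the equations
\[
\delta_1^3-4\delta_0\delta_1\delta_2+8\delta_0^2\delta_3=0\quad\text{identically in }y.
\]
If $\Delta=0$, they hold and the form is reducible. Otherwise expand $\sqrt{\Delta(y+\epsilon)}=\sum s_j\epsilon^j$. The equations say that $s_3=0$, which is true when $\Delta$ is a square. Conversely, $s_3=0$ gives $4s_4=s_3'=0$. Then $\Delta(y+\epsilon)$ and $(s_0+s_1\epsilon+s_2\epsilon^2)^2$ agree modulo $\epsilon^5$, so they are equal. Thus all roots of $\Delta$ have even multiplicity, and the form is reducible.

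Let $q$ be even. Let $Q_r$ be the lift of the form to $\PP^3$ in which $z_{10}z_{01}$ has coefficient $r$. It is a product of linear forms if and only if its adjugate form vanishes. In that case the Pfaffian of its polar form,
\[
\pi(r)=r^2+a_{11}r+a_{10}a_{12}+a_{01}a_{21},
\]
vanishes as well. Modulo $\pi(r)$, the coefficients of the adjugate are $A_ir+B_i$, where $A_i$ and $B_i$ have degrees two and three in the $a_{ij}$. They have a common root with $\pi$ if and only if all the $A_iB_j-A_jB_i$ and all the resultants of $\pi$ and $A_ir+B_i$ vanish. These equations have degrees five and six.
\end{proof}

\begin{lemma}\label{absirr}
Let $1\le m<n$, and put $x=\lambda_m$, $y=\lambda_0$ and $\mu=(\lambda_{m+1},\dots,\lambda_{n-1})$. Let $Y\subseteq(\PP^1)^n$ be irreducible and $\sigma$-invariant, with $K(Y)$ of degree two over the purely transcendental field $K(x,\mu)$. Suppose that $\Phi(x,y;\mu)$ vanishes on $Y$, is irreducible over $K(\mu)$, has degree two in $x$ and in $y$, and has nonzero discriminant in $y$. Then $\Phi$ is irreducible over the algebraic closure of $K(\mu)$.
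\end{lemma}

\begin{proof}
For each $j$, the field $K(Y)$ is a separable quadratic extension of the field generated by the variables other than $\lambda_j,\dots,\lambda_{j+m-1}$. It is therefore given by $w^2=c_j$ or by $w^2+w=c_j$, for some rational function $c_j$ of those variables. Regard the $c_j$ as classes in $K(\lambda_0,\dots,\lambda_{n-1})$, modulo squares or modulo the elements $h^2+h$ respectively.

If the conclusion fails, $\Phi$ is a product of two conjugate bilinear forms over a separable quadratic extension of $K(\mu)$. This extension generates $K(Y)$ over both $K(x,\mu)$ and $K(y,\mu)$. So $c_0$ and $c_1$ have the same class. Applying $\sigma$ shows that all the $c_j$ have the same class.

This class has a representative free of $\lambda_j$, for each $j$. Suppose it has a representative $c$ free of $\lambda_0,\dots,\lambda_{j-1}$. Substituting a general constant for $\lambda_j$ in the relation between $c$ and $c_j$ gives a representative free of $\lambda_0,\dots,\lambda_j$. By induction the class is constant, hence trivial. This contradicts the choice of $c_0$.
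\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros}]
Suppose that $P$ vanishes identically in $\lambda_0$ at each of its rational zeros. Take $\Phi=P$ with $x=\lambda_1$, $y=\lambda_0$ and $k=n-1$.

The discriminant of $P$ in $y$ is nonzero. In odd characteristic this holds because $P$ is irreducible. In characteristic two its vanishing would make every partial derivative of the cyclic form $P$ vanish, so $P$ would be a square. By \eqref{digits}, $y_1\ne y_2$.

Since $P$ is cyclic, $\Phi_Z(\cdot,y_0)$ is obtained, up to a constant, by raising the coefficients of $\Phi_Z(x_0,\cdot)$ to the $q$-th power. So we may take $x_j=y_j^q$.

Fix $j$ and a place $v$, and put $d_x=d(x_j,x_0)$ and $d_y=d(y_j,y_0)$. The valuation of $\Phi_Z(x_0,y_0)$ is at least $\max(d_x,d_y)$. Thus \eqref{ineq} holds unless $d_x$ and $d_y$ are both positive. In that case $Z\equiv y_j^q\equiv Z^{q^n}$, and the chain reduces to a rational zero of $P$. Let $\varpi$ be a uniformizer of $K(Z)$ below $v$. The zeros of $Z^{q^n}-Z$ on $\PP^1$ are simple, so $\min(d_x,d_y)\le v(\varpi)$. By our assumption $\varpi$ divides $\Phi_Z(x_0,\cdot)$, and hence also $\Phi_Z(\cdot,y_0)$. Therefore
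\[
v\bigl(\Phi_Z(x_0,y_0)\bigr)\ge v(\varpi)+\max(d_x,d_y)\ge d_x+d_y.
\]
Lemmas \ref{split} and \ref{lift} now contradict Lemma \ref{absirr} with $m=1$.
\end{proof}

\section{The determinant of a scattered subspace}\label{s3}

From now on $q\ge13$, $n\ge3$, and $U$ is a maximum scattered subspace of $\F_{q^n}^2$. Let $E\subseteq(K^2)^n$ be the $K$-span of the vectors $(u,u^q,\dots,u^{q^{n-1}})$ with $u\in U$. It has dimension $n$. For $\lambda\in K^n$ define
\[
M(\lambda):E\oplus E\longrightarrow(K^2)^n,\qquad (u,v)\longmapsto(v_i-\lambda_iu_i)_i,
\]
and put $F(\lambda)=\det M(\lambda)$. After homogenization, $F$ is a cyclic form of degree two in each variable. It is \emph{invariant}, meaning unchanged by the simultaneous action of $\mathrm{SL}(2,K)$ on all variables.

The map $M(\xi^*)$ is the $K$-linear extension of the map $(u,v)\mapsto v-\xi u$ on $U\oplus U$. Hence $U$ is scattered precisely when
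\begin{equation}\label{scatt}
F(\xi^*)\ne0\quad\text{for all }\xi\in\F_{q^n}\setminus\F_q.
\end{equation}
For $U=U_f$ this is the familiar condition that $f(\xi X)-\xi f(X)$ be invertible; see \cite{BZZ}.

The factors of an invariant form are invariant. In affine coordinates an invariant form is homogeneous, and its degree is half the sum of its degrees in the individual variables. So a nonconstant invariant form vanishes when all its variables coincide. A multilinear one has an even number $2t$ of variables, and vanishes when $t+1$ of them coincide.

\begin{prop}\label{factors}
All irreducible factors of $F$ are multilinear. If $n$ is odd, there are a divisor $m\ge3$ of $n$ and an integer $s$ coprime to $m$ such that $F$ has exactly $m$ irreducible factors, permuted cyclically by $\sigma$. Each factor involves exactly the variables in two residue classes modulo $m$, and these classes differ by $s$.
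\end{prop}

\begin{proof}
Let $d>1$ divide $n$. By \eqref{scatt} with $\xi\in\F_{q^d}$, no factor has all its variables in a single class modulo $d$.

Suppose that an irreducible factor $P$ has degree two in $\lambda_j$. If $P$ involves $\lambda_l$, then $\sigma^{j-l}P$ involves $\lambda_j$ and so is proportional to $P$. Hence the indices occurring in $P$ form a coset of a subgroup, and $P$ has degree two in each of them. By the previous paragraph, $F$ is proportional to $P$. The rational zeros of $F$ are the points $(\xi,\dots,\xi)$ with $\xi\in\PP^1(\F_q)$. At such a point $F$ vanishes identically in $\lambda_0$, since $E$ contains a nonzero vector $u$ with $u_0=0$. This contradicts Theorem \ref{zeros}.

Now let $n$ be odd. Let $G$ be an irreducible factor whose $\sigma$-orbit, up to scalars, has length $m$, and put $m'=\gcd(m,n)$. The variables of $G$ fill some number $r$ of classes modulo $m'$. Each class has odd size, so $r$ is even. Each variable occurs in $rm/m'$ members of the orbit, and this number is at most two. Hence $r=2$, $m=m'$, and the orbit exhausts $F$. The difference of the two classes is coprime to $m$ by the first paragraph.
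\end{proof}

\section{Each factor involves only two variables}\label{s4}

\begin{prop}\label{m=n}
If $n$ is odd, then $m=n$ in Proposition \ref{factors}.
\end{prop}

Suppose instead that $t=n/m\ge3$. We show that the common zeros of all the factors include a rational point forbidden by \eqref{scatt}.

Let $X_e\in(\PP^1)^t$ consist of the variables $\lambda_i$ with $i\equiv es\pmod m$. Denote the factors by $G_e(X_e,X_{e+1})$ for $e\in\Z/m$, and let $Y$ be their common zero scheme. Put $\dg c=(c,\dots,c)$. The form $G_e(\dg c,X)$ vanishes when a coordinate $w_l$ of $X$ equals $c$. So
\begin{equation}\label{diag}
G_e(\dg c,X)=\gamma_e\prod_{l=1}^t(w_l-c)=\pm G_e(X,\dg c).
\end{equation}
Here $\gamma_e\ne0$, by \eqref{scatt} with $\xi\in\F_{q^m}$. In particular $G_e(X,\cdot)$ is never zero, and up to a scalar it determines $X$ up to order. The same holds for $G_e(\cdot,X)$.

Let $B$ be the variety of tuples $(X_1,\dots,X_{m-1})$ with $G_1=\dots=G_{m-2}=0$. It is a tower of flat families of hypersurfaces with absolutely irreducible generic fibres. So $B$ is irreducible, of dimension $n-t-m+2$. Any two multilinear forms on $(\PP^1)^t$ have a common zero. Hence the pair $(X_1,X_{m-1})$ is arbitrary on $B$ if $m\ge5$, while it satisfies one equation if $m=3$. The fibre of $Y$ over a point of $B$ is given by $H_1=H_2=0$, where
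\[
H_1=G_0(\cdot,X_1),\qquad H_2=G_{m-1}(X_{m-1},\cdot).
\]

\medskip\noindent\textbf{Step 1.} \emph{Every component of $Y$ has dimension $n-m$ and dominates $B$. Consequently it dominates each hypersurface $G_e=0$.}

Every component has dimension at least $n-m$. So it suffices to show that $H_1$ and $H_2$ have no common factor at the generic point of $B$, or at the generic point of an $\mathrm{SL}(2,K)$-invariant prime divisor of $B$. Call this subvariety $D$.

Suppose first that $X_1$ or $X_{m-1}$ is generic on $D$. Then one of $H_1,H_2$ is irreducible, so a common factor makes them proportional. Then $X_{m-1}$ is a permutation of $X_1$. This gives $\dim D\le\dim B-(t-1)$, which is impossible.

Suppose next that $X_1$ ranges over an invariant divisor $D_1$. By flatness, $D$ maps onto a component of $\{X_1\in D_1,\ G_1=0\}$. If $X_2$ were not generic on that component, it would equal $D_1\times D_2$ with $D_2$ closed and invariant. Such a $D_2$ contains every $\dg c$, contradicting \eqref{diag}. So $X_2$ is generic on $D$, and then so are $X_3,\dots,X_{m-1}$. We are back in the first case.

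The last assertion of the step follows because any class can play the role of $X_0$.

\medskip\noindent\textbf{Step 2.} \emph{$Y$ has at most two components. Each of them maps onto $B\times(\PP^1)^{t-2}$ when any two coordinates $\lambda_i,\lambda_{i+m}$ of $X_0$ are forgotten.}

On a component $Y'$, the coordinates of $X_0$ have transcendence degree $t-2$ over $K(B)$, and each is algebraic over the others. So they fall into at least two \emph{blocks}, the series classes of their algebraic matroid. Deleting $r$ coordinates of one block leaves transcendence degree $t-r-1$. Deleting two coordinates from different blocks leaves $t-2$ independent ones, and we then say that $Y'$ \emph{separates} the two. Two bilinear equations with finitely many solutions have at most two. Hence each pair is separated by at most two components.

Let $R$ be a set of $r$ coordinates in one block, and let $X'$ be the rest of $X_0$. By Step 1, both $(X',X_1)$ and $(X',X_{m-1})$ are generic on $Y'$. So $H_1$ and $H_2$ are irreducible as forms in $R$. They have a common zero set of dimension $r-1$, so they are proportional.

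Let $\delta$ be the transcendence degree over $K(X')$ of the ratios of the coefficients of $H_2$, as a form in $R$. These ratios lie in $K(X',X_1)$. So $X_{m-1}$ has transcendence degree at most $t-\delta$ over $K(X',X_1)$. On the other hand, $(X',X_1,X_{m-1})$ has transcendence degree at least $2t+(t-r-1)$ if $m\ge5$, and at least one less if $m=3$. Subtracting $2t-r$ gives
\begin{equation}\label{delta}
\delta\le1\ \text{ if }m\ge5,\qquad \delta\le2\ \text{ if }m=3.
\end{equation}

We claim that $\delta\ge2$ when $r\ge2$, and that $\delta\ge3$ when $r\ge4$. It suffices to prove this after specializing all coordinates of $X'$ to $\infty$. Writing $X=X_{m-1}$, the form $H_2$ then becomes
\[
g(\lambda,X)=\sum_{I\subseteq R}c_I(X)\prod_{i\in R\setminus I}\lambda_i,
\]
where $c_I$ is homogeneous of degree $|I|$ and has degree at most one in each variable. The polynomial $g$ is unchanged when all variables are translated by the same constant. By \eqref{diag} we may scale so that $g(\lambda,\dg c)=\prod(\lambda_i-c)$. Thus $c_\emptyset=1$ and no $c_I$ is zero.

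Put $\ell=c_{\{i\}}$ for some $i\in R$, so that $\ell(X+\dg a)=\ell(X)-a$. The coefficients of $g(\lambda-\dg\ell,X)$ in $\lambda$ are homogeneous and translation invariant in $X$. They therefore have transcendence degree $\delta-1$. If $\delta\le2$, they are scalar multiples of powers of one homogeneous polynomial $S$, and every $c_I$ is a polynomial in $\ell$ and $S$.

For $|I|=2$, the polynomial $c_I$ is not a multiple of $\ell^2$. Hence $\delta\ge2$ and $\deg S\le2$. For $|I|=4$, the polynomial $c_I$ would then be a product of four members of the pencil $\langle\ell,S\rangle$, or of two members of the pencil $\langle\ell^2,S\rangle$. These factors must have degree at most one in each variable, and must involve disjoint sets of variables. In the first case they would be linearly independent. In the second case the pencil has at most one member of that kind, up to scalars. Both are impossible, and the claim follows.

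If $m\ge5$, then \eqref{delta} shows that all blocks are singletons, and the step is proved. If $m=3$, blocks have size at most three. As $t$ is odd and there are at least two blocks, each component separates more than half of all pairs. So there are at most three components, and $\sigma^6$ fixes each of them. Since $t$ is odd, the partition into blocks is then invariant under $i\mapsto i+3$. Hence every component separates every pair $\lambda_i,\lambda_{i+3}$, and there are at most two components.

\medskip\noindent\textbf{Step 3.} \emph{Every component of $Y$ is generically reduced and $\sigma$-invariant.}

Let $B'\subseteq B$ be the subvariety on which $X_1=\dg c$, where $c$ is the first coordinate of $X_2$. It is irreducible and defined over $\F_{q^n}$. By \eqref{diag}, the Jacobian of $G_1,\dots,G_{m-2}$ has full rank at its generic point.

The variety $B'$ has a point with $c=0$ and $X_{m-1}=(0,\infty,\dots,\infty)$. At that point $H_2$ is a nonzero homogeneous linear polynomial in the affine coordinates of $X_0$. As $t\ge3$, there is a pair $\lambda_i,\lambda_{i+m}$ such that this polynomial does not vanish identically on $\lambda_i=\lambda_{i+m}=0$.

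Now take a generic point of $B'$ and generic values of the other coordinates of $X_0$. The fibre of $Y$ is given by $(\lambda_i-c)(\lambda_{i+m}-c)=H_2=0$, and $H_2(c,c)\ne0$. It consists of two simple points, both rational over the function field of $B'\times(\PP^1)^{t-2}$ over $\F_{q^n}$. These are smooth points of $Y$, and by Step 2 every component contains one of them. So every component is generically reduced and fixed by $\sigma^n$. There are at most two components and $n$ is odd, so each is fixed by $\sigma$.

\medskip\noindent\textbf{Step 4.} \emph{The contradiction.}

Put $x=\lambda_m$, $y=\lambda_0$ and $\mu=(\lambda_{m+1},\dots,\lambda_{n-1})$. For $1\le e<m$, let $z_e$ be the variable among $\lambda_1,\dots,\lambda_{m-1}$ that belongs to $X_e$. In homogeneous coordinates the equations of $Y$ read
\[
z_1\wedge a=0,\qquad z_{e+1}\wedge N_ez_e=0\quad(1\le e\le m-2),\qquad b\,z_{m-1}=0.
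\]
The $N_e$ are $2\times2$ matrices depending on $\mu$. The column $a$ and the row $b$ depend on $\mu$ and are bilinear in $x,y$. Set
\[
\Phi=b\,N_{m-2}\cdots N_1a.
\]
This form has degree two in each of $x,y,\mu_i$, and it is nonzero by Step 1.

For fixed $x$ and $\mu$, the equations form a cycle of $m$ bilinear equations in $\lambda_0,\dots,\lambda_{m-1}$. Each has nonzero determinant because $G_e$ is irreducible, and by \eqref{digits} this remains true on the chain, with $k=n-m$. So the solutions correspond, with multiplicity, to the roots of $\Phi$ in $y$. Each single unknown distinguishes the solutions.

These roots are distinct. Otherwise the Jacobian minor of the $G_e$ with respect to $\lambda_0,\dots,\lambda_{m-1}$ vanishes on a component $Y'$. By Step 3, so does the minor for any $m$ consecutive variables. By Step 1, the column of a variable $\lambda_i$ in $X_e$ has exactly two nonzero entries on $Y'$, namely $\partial_iG_{e-1}$ and $\partial_iG_e$. Let $\kappa_i$ be their ratio. The vanishing of the minors says that $\kappa_j\cdots\kappa_{j+m-1}=-1$ for all $j$. Hence $\kappa_i=\kappa_{i+m}$, and the Jacobian has rank less than $m$ on $Y'$. This contradicts Step 3.

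By \eqref{digits}, there are two distinct points $P_1,P_2$ of $Y$ over the chain with $x=x_0$. They have $y=y_1$ and $y=y_2$. The points $\sigma P_1,\sigma P_2$ are the points of $Y$ with the same $\mu$ and with $y=y_0$. Their $x$-coordinates $x_1\ne x_2$ are the roots of $\Phi_Z(\cdot,y_0)$.

We verify \eqref{ineq}. Fix $j$ and a place $v$, and put $d_x=d(x_j,x_0)$ and $d_y=d(y_j,y_0)$. Let $z_e$ and $z_e'$ be the coordinates of $P_j$ and $\sigma P_j$. Evaluate $A=N_{e-1}\cdots N_1a$ and $C=bN_{m-2}\cdots N_e$ at $(x_0,y_0)$. Then
\[
(z_e\wedge z_e')\,\Phi_Z(x_0,y_0)=(A\wedge z_e')(Cz_e)+(z_e\wedge A)(Cz_e').
\]
The factors involving $z_e$ have valuation at least $d_y$. Those involving $z'_e$ have valuation at least $d_x$. It follows that
\[
v\bigl(\Phi_Z(x_0,y_0)\bigr)\ge d_x+d_y-d^*,\qquad\text{where } d^*=\min\bigl(d_x,\,d_y,\,\min_e d(z_e,z_e')\bigr).
\]
Suppose $d^*>0$. Then $P_j$ reduces to a rational point of $Y$, which by \eqref{scatt} has all coordinates equal. As in Section \ref{s2}, $d^*\le v(\varpi)$, since $Z^{q^n}-Z$ has simple zeros. The matrix $N_1$ involves $2t-2>t$ of the variables of $G_1$, so it is divisible by $\varpi$. Repeating the estimate with $N_1/\varpi$ gains $v(\varpi)$. This proves \eqref{ineq}.

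By Lemmas \ref{split}, \ref{lift} and \ref{absirr}, no component of $Y$ has degree two over $K(x,\mu)$. So $Y$ has two components $Y',Y''$, each of degree one over $K(x,\mu)$. By Step 3 they also have degree one over $K(y,\mu)$. Their projections give a factorization $\Phi=\Phi'\Phi''$ into forms that are bilinear in $x,y$ with nonzero determinant. By \eqref{digits}, $\Phi'_Z$ and $\Phi''_Z$ are still irreducible, so they are the two factors in Lemma \ref{split}.

Say $P_1\in Y'$. Then $\Phi'_Z$ vanishes at $(x_0,y_1)$, and hence at $(x_2,y_0)$ by Lemma \ref{split}. It also vanishes at $(x_1,y_0)$, because $\sigma P_1\in Y'$. Thus $\Phi'_Z(\cdot,y_0)=0$, which is absurd. This proves Proposition \ref{m=n}.\qed

\section{Recovering the subspace from its determinant}\label{s5}

Let $n$ be odd, and let $\theta$ be the map $x\mapsto x^{q^s}$. Relabel the indices so that $E$ is spanned by the vectors $(u^{\theta^i})_i$ with $u\in U$. Then $E$ is invariant under the semilinear shift $\tau$ defined by $(\tau u)_{i+1}=u_i^\theta$. By Proposition \ref{m=n},
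\begin{equation}\label{cycle}
F=c\prod_{i\in\Z/n}(\lambda_i-\lambda_{i+1}),\qquad c\ne0.
\end{equation}
We call the pairs $\{i,i+1\}$ \emph{edges}, and the intervals of $\Z/n$ \emph{arcs}. Let $e(\lambda)$ be the number of edges on which $\lambda$ is constant.

A \emph{relation} is an element $\varphi=(\varphi_i)$ of the annihilator $E^\perp$ of $E$. The functionals vanishing on the image of $M(\lambda)$ are the $\varphi\in E^\perp$ with $(\lambda_i\varphi_i)_i\in E^\perp$. We refer to this space as the cokernel. The space $E^\perp$ comes from the trace dual $U^\perp$ in the same way as $E$ comes from $U$. Hence $U^\perp$ is maximum scattered and also satisfies \eqref{cycle}.

We use the following standard fact. If a matrix has corank $\kappa$ at a point, its determinant vanishes there to order at least $\kappa$. The term of order $\kappa$ is a nonzero multiple of the determinant of the derivative, viewed as a pairing between kernel and cokernel. In particular
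\begin{equation}\label{corank}
\dim\ker M(\lambda)\le e(\lambda).
\end{equation}

For $T\subseteq\Z/n$, let $\rho(T)$ be the dimension of the projection of $E$ to $(K^2)^T$, and put $b(T)=\rho(T)-|T|$. The function $b$ is submodular and invariant under shifts. The corresponding function for $U^\perp$ is $T\mapsto b(\Z/n\setminus T)$.

The relations supported on $T$ form a space of dimension $|T|-b(T)$. Apply \eqref{corank} to a point $\lambda$ that is zero on $T$ and has distinct nonzero coordinates elsewhere. For $\emptyset\ne T\ne\Z/n$ this gives
\begin{equation}\label{arcs}
b(T)\ge\text{the number of maximal arcs of }T.
\end{equation}
Let $\beta_j$ be the value of $b$ on an arc of length $j$. By submodularity, the increments of $\rho$ along a growing arc are nonincreasing. So they stay positive until $\rho$ reaches $n$, and
\begin{equation}\label{concave}
\beta_j\ge\min(\beta_i,\,n-j)\qquad(i\le j).
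\end{equation}

Suppose that $\beta_2=1$, which always holds when $n=3$. Then there are nonzero $\F_{q^n}$-linear forms $x,y$ with $y=x^\theta$ on $U$. They are not proportional, since otherwise $\ker x$ would meet $U$ in dimension at least $n-1$. So $U$ is of pseudoregulus type.

From now on $\beta_2=2$ and $n\ge5$. By \eqref{arcs} and \eqref{concave},
\begin{equation}\label{two}
b(T)\ge2\qquad\text{whenever }2\le|T|\le n-2.
\end{equation}

\begin{lemma}\label{three}
Let $w\in\{2,3\}$ and $n\ge2w+1$. Suppose that $\beta_w=w$ and that there is a nonzero relation $\varphi$ supported on $\{0,1,w\}$. Then $w=2$ and $U$ is of LP type.
\end{lemma}

\begin{proof}
On an arc of length $j\ge w$ we have $\rho=\min(j+w,n)$. So $\varphi$ is unique up to a scalar, and we may take it defined over $\F_{q^n}$. It says that
\[
x+y^\theta+(x')^{\theta^w}=0\quad\text{on }U,
\]
for linear forms $x,y,x'$ with $x,x'\ne0$. There is also a vector $g\in E$ supported on $[0,w]$, and $g_0\ne0$.

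Let $\lambda$ be zero on $[0,n-w-1]$, with distinct nonzero coordinates elsewhere. The kernel of $M(\lambda)$ has basis $(\tau^jg,0)$ and the cokernel has basis $\tau^i\varphi$, where $0\le i,j<n-2w$. But $F$ vanishes at $\lambda$ to order $n-w-1>n-2w$. Hence
\[
\det\Bigl(\sum_l\delta_l\,(\tau^i\varphi)_l\bigl((\tau^jg)_l\bigr)\Bigr)_{i,j}=0
\]
identically in the $\delta_l$. The variable $\delta_l$ occurs only in the entries with $i,j\le l$. So the coefficient of $\delta_0\cdots\delta_{n-2w-1}$ is a product of conjugates of $x(g_0)$, and $x(g_0)=0$.

The supports of $\tau^{-w}\varphi$ and $g$ meet only in $0$, so $x'(g_0)=0$ as well. Thus $x'$ is proportional to $x$. If $y$ were also a multiple of $x$, then $x$ would map $U$ into the kernel of a nonzero $\theta$-polynomial of $\theta$-degree $w$. That kernel has dimension at most $w$, so $\ker x$ would meet $U$ in dimension at least two. Hence $x,y$ are coordinates, and in them
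\[
U=\{(x,\ ax^{\theta^{-1}}+a'x^{\theta^{w-1}}):x\in\F_{q^n}\},\qquad aa'\ne0.
\]
For $w=2$ this is of LP type; the norm condition follows from \cite{Za}.

For $w=3$, the kernel of $M(\lambda)$ is given by
\[
a_i(\lambda_{i-1}-\lambda_i)x_{i-1}+a_i'(\lambda_{i+2}-\lambda_i)x_{i+2}=0\qquad(i\in\Z/n),
\]
where $a_i,a_i'$ are conjugates of $a,a'$. Take $\lambda_0=\lambda_1$, $\lambda_2=\lambda_3$ and $\lambda_4=\lambda_5$, with no other coincidences. Then $x_3=x_5=x_7=0$, and $x_j=0$ implies $x_{j+3}=0$. So the kernel is zero, contrary to \eqref{cycle}.
\end{proof}

If $\beta_3=2$, which always holds when $n=5$, then $U$ is of LP type by Lemma \ref{three}. It remains to derive a contradiction from $\beta_3=3$. In that case $n\ge7$, and
\begin{equation}\label{wide}
\beta_j\ge3\qquad(3\le j\le n-3).
\end{equation}
The same holds for $U^\perp$. By Lemma \ref{three}, applied also with $\theta^{-1}$ in place of $\theta$, neither $U$ nor $U^\perp$ has a nonzero relation supported on a translate of $\{0,1,3\}$ or of $\{0,2,3\}$.

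We need two known results.
\begin{itemize}
\item Rado's theorem \cite{Ra}, in its form for generic vectors \cite{Lo}. Let $C,L\subseteq\Z/n$, and let the points $p_l\in\PP^1$ for $l\in L$ be algebraically independent. The vectors $u\in E$ with $u_i=0$ on $C$ and $u_l\in p_l$ on $L$ form a subspace of codimension
\begin{equation}\label{rado}
\min_{C\subseteq T\subseteq C\cup L}\bigl(\rho(T)+|L\setminus T|\bigr).
\end{equation}
Comparing dimensions, all these vectors vanish on any $T$ that attains the minimum.
\item The polynomial $\det(A+\mathrm{diag}(X_1,\dots,X_r))$ is irreducible if and only if the matrix $A$ is irreducible, that is, not block triangular after a simultaneous permutation of rows and columns \cite{Sc}.
\end{itemize}

\subsection*{Planes determined by four indices}

Let $S\subseteq\Z/n$ have size four, let $L$ be its complement, and take algebraically independent points $p_l$ for $l\in L$. Put
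\[
E(p)=\{u\in E:u_l\in p_l\text{ for all }l\in L\}.
\]
For distinct $j,k\in S$, let $P_{jk}$ be the determinant of the $n$ linear conditions $u_j=u_k=0$ and $u_l\in p_l$ on $E$. It is a multilinear form in all the $p_l$, and it is nonzero by \eqref{two} and \eqref{rado}. So $\dim E(p)=4$, and no nonzero vector of $E(p)$ vanishes at two indices of $S$.

A \emph{solution for $S$} is a two-dimensional subspace $W\subseteq E(p)$ whose projection to the $j$-th factor has rank at most one for every $j\in S$. That projection is then a point $p_j$ of $\PP^1$. Moreover $W=E\cap\bigoplus_ip_i$, because a three-dimensional space with this property would contain a nonzero vector vanishing at two indices of $S$.

In suitable bases the four projections of $E(p)$ are $(u,v)\mapsto u$, $v$, $u+v$ and $A_1u+A_2v$. The solutions are the planes spanned by $(w,0)$ and $(0,w)$, where $A_1w=\chi A_2w$. So solutions exist, and there are either at most two or a connected one-parameter family. The number $\chi$ is a cross-ratio of the kernels of the four projections on $W$.

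Take $S=\{0,1,2,3\}$. Up to a factor, $\det(A_1-\chi A_2)$ is the binary quadratic $\Psi(\chi)$ whose values at $0,\infty,1$ are $P_{02}P_{13}$, $P_{03}P_{12}$ and $P_{01}P_{23}$.

\begin{lemma}\label{irr}
The forms $P_{02}$ and $P_{13}$ are irreducible.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $P_{02}$. In general coordinates on the factors $K^2$, it is a nonzero multiple of $\det(A+\mathrm{diag}(p_l))$ for some matrix $A$. If $A$ is reducible, there is a set $T=\{0,2\}\cup L'$ with $\emptyset\ne L'\subsetneq L$ and $b(T)=2$. By \eqref{arcs}, $T=[-r,0]\cup\{2\}$ with $1\le r\le n-5$.

The case $r=1$ gives a relation supported on $\{-1,0,2\}$. The case $r=n-5$ gives a relation for $U^\perp$ supported on $\{1,3,4\}$. Both have been excluded. In the other cases, $T\cap(T+1)$ and $T\cup(T+1)$ are arcs of lengths $r\ge2$ and $r+4\le n-2$. Submodularity and \eqref{two} give $\beta_r=\beta_{r+4}=2$. By \eqref{wide}, $r=2$ and $n=8$, but $n$ is odd.
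\end{proof}

Fix a solution $W$ for $S=\{0,1,2,3\}$, and a generic basis $(u,v)$ of $W$. Where $W$ has nonzero projection, define $\lambda_i$ by $v_i=\lambda_iu_i$. At the $z$ remaining indices, choose new algebraically independent $\lambda_i$. Then $(u,v)\in\ker M(\lambda)$, and $\lambda_0,\dots,\lambda_3$ are distinct.

Let $\mathcal A$ be the set of edges on which $\lambda$ is constant, and put $e=|\mathcal A|$. Let $\Lambda\subseteq K^n$ be the linear space of points constant on every edge of $\mathcal A$. It has dimension $n-e$.

\begin{lemma}\label{generic}
The point $\lambda$ is generic in $\Lambda$. The kernel of $M(\lambda)$ has dimension $e\ge1$, and $(u,v)$ is projectively generic in it. Moreover:
\begin{enumerate}
\item[(i)] $u_i\ne0$ for all $i$;
\item[(ii)] no nonzero $\varphi$ in the cokernel of $M(\lambda)$ has $\varphi_i(u_i)=0$ for all $i$.
\end{enumerate}
\end{lemma}

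\begin{proof}
The plane $W$ determines $n-4-z$ of the independent points $p_l$. The choice of a basis up to scalars adds three to the transcendence degree, and the new $\lambda_i$ add $z$. So the pair consisting of $\lambda$ and the projective class of $(u,v)$ has transcendence degree at least $n-1$. By \eqref{corank} this degree is at most $(n-e)+(e-1)$. Equality must hold throughout, which gives the first assertions. In particular $\chi$ is transcendental over $K$.

(i) Suppose that $W$ has zero projection at some $l\in L$. Then $W$ is a solution for every value of $p_l$, so $\chi$ is algebraic over the field generated by the other $p_{l'}$. Its minimal polynomial, with denominators cleared, is a factor of $\Psi$ that does not involve $p_l$. The constant coefficient of this factor divides $P_{02}P_{13}$, so it lies in $K$ by Lemma \ref{irr}. Since $\Psi$ is homogeneous in each $p_{l'}$, all coefficients of the factor lie in $K$. Then $\chi\in K$, a contradiction.

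(ii) Let $N(\delta)$ be the derivative of $M$ at $\lambda$ in the direction $\delta$, viewed as a pairing between kernel and cokernel. The corank of $M$ is constant near $\lambda$ along $\Lambda$, so $N(\delta)=0$ for $\delta$ tangent to $\Lambda$. Thus $N$ depends only on the $e$ differences $\delta_i-\delta_{i+1}$ for $\{i,i+1\}\in\mathcal A$. By \eqref{cycle}, $\det N(\delta)$ is a nonzero multiple of their product. So the corank of $N(\delta)$ is at most the number of these differences that vanish.

It follows that the pairs $(\delta\bmod\Lambda,\omega)$ with $N(\delta)\omega=0$ form a variety of dimension at most $e$. Hence for generic $\omega$ in the kernel, the map $\delta\mapsto N(\delta)\omega$ is injective modulo $\Lambda$. It is then surjective, since both spaces have dimension $e$. For $\omega=(u,v)$ this is (ii).
\end{proof}

Put $W'=E^\perp\cap\bigoplus_ip_i^\perp$. It has dimension two and is a solution for $U^\perp$. Lemma \ref{generic} applies to it, and gives a point $\lambda'$.

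\subsection*{Counting conjugate components}

Let $\mathcal Y\subseteq(\PP^1)^n$ be the locus of points $p$ at which the map $E\to\bigoplus_iK^2/p_i$ has a kernel of dimension at least two. Near our point $p$ it is defined by four equations. Their differentials are given by the coordinatewise products of the vectors of $W$ and $W'$, after identifying each $p_i$ and $p_i^\perp$ with the ground field. So the $i$-th column of their $4\times n$ Jacobian matrix $J$ is a nonzero multiple of
\[
(1,\lambda_i)\otimes(1,\lambda_i').
\]
A linear dependence among the rows gives $\varphi,\varphi'\in W'$, not both zero, with $\varphi'_i=\lambda_i\varphi_i$ for all $i$. Then $\varphi\ne0$ lies in the cokernel of $M(\lambda)$, contrary to Lemma \ref{generic}(ii). Hence $J$ has rank four.

Thus $\mathcal Y$ is smooth of dimension $n-4$ at $p$, and $p$ is a generic point of a component $\mathcal Y_0$. Call a set $S'$ of four indices a \emph{basis} if the corresponding columns of $J$ are independent. In that case the $p_l$ with $l\notin S'$ are algebraically independent, and $W$ is an isolated solution for $S'$.

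\begin{lemma}\label{clusters}
No three of the $\lambda_i$ are equal, and no three of the $\lambda_i'$ are equal.
\end{lemma}

\begin{proof}
By duality it suffices to treat $\lambda$. Let $C$ be the set of indices at which $\lambda$ takes a given value. Since $\lambda$ is generic in $\Lambda$, the set $C$ is an arc. It contains at most one of $0,1,2,3$, so $|C|\le n-3$.

Choose a basis $S'$ that meets $C$, and let $L'$ be its complement. Some vector of $W$ vanishes exactly on $C$. So the minimum in \eqref{rado}, for $C$ and $L'$, is less than $n$, and it is attained at $T=C$. This gives $b(C)\le3-|C\cap S'|\le2$. By \eqref{wide}, $|C|\le2$.
\end{proof}

View the columns of $J$ as points of the quadric $\PP^1\times\PP^1\subseteq\PP^3$. Two columns can coincide only along an edge of $\mathcal A$, and these edges are disjoint. A line through three distinct points of the quadric is a ruling. So by Lemma \ref{clusters}, any three distinct points among the columns are independent. In particular, two different planes share at most four columns.

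Let $d\mid n$ be the least period of $\mathcal A$, and put $h=n/d$. The set $\mathcal A$ is nonempty and misses the three edges inside $[0,3]$. Hence $d\ge5$, and
\begin{equation}\label{pairs}
e\le h(d-3)/2=(n-3h)/2.
\end{equation}
The component $\mathcal Y_0$ determines $\mathcal A$, and by Lemma \ref{generic} it is determined by $\mathcal A$. So $\mathcal Y_0$ has exactly $d$ conjugates under $\tau$, and the set of bases is invariant under the shift by $d$.

Each set of four indices has at most two isolated solutions. It is therefore a basis for at most two of these conjugates. If $\nu$ denotes the number of bases, then
\begin{equation}\label{upper}
\nu\le\frac2d\binom n4=\frac h2\binom{n-1}3.
\end{equation}

By \eqref{pairs}, the number of independent triples of columns is at least
\[
\binom n3-\frac{(n-3)(n-2)}2>\binom{n-1}3.
\]
If every plane missed at least $2h$ columns, then $4\nu>2h\binom{n-1}3$, contrary to \eqref{upper}. So some plane contains at least $n-2h+1$ columns.

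Two different such planes would give $n\le4h+2$. This is impossible, since $n\ge7$, $n\ge5h$ and $h$ is odd. So the plane is unique, and its set of columns is invariant under the shift by $d$. It therefore misses exactly $h$ columns and contains $n_0=n-h\ge4n/5$ of them.

Each independent triple in this plane forms a basis with each of the $h$ missing columns. By \eqref{pairs},
\[
\frac{6\nu}h\ \ge\ 6\binom{n_0}3-6e(n_0-2)\ \ge\ (n_0-2)(n_0^2-10n_0+6n)\ \ge\ \Bigl(\frac{4n}5-2\Bigr)\Bigl(\frac{16n^2}{25}-2n\Bigr).
\]
Twice the right-hand side exceeds $(n-1)(n-2)(n-3)$ by
\[
\frac3{125}(n-5)(n^2+15n-50),
\]
which is positive. This contradicts \eqref{upper}. Hence $\beta_3=3$ is impossible, and Theorem \ref{main} is proved.\qed

\section{The associated MRD-codes and linear sets}\label{s6}

A maximum scattered linear set of $\mathrm{PG}(1,q^n)$ is the set of points spanned by the nonzero vectors of a maximum scattered subspace. An $\F_q$-linear MRD-code in $\F_q^{n\times n}$ with minimum distance $n-1$ and left idealiser isomorphic to $\F_{q^n}$ is equivalent to $\langle X,f\rangle_{\F_{q^n}}$ for some scattered polynomial $f$. Equivalent subspaces $U_f$ give equivalent codes; see \cite[Section 5]{Sh} and \cite[Section 1]{BLMT}. Theorem \ref{main} therefore gives the following.

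\begin{cor}
Let $q\ge13$ and let $n\ge3$ be odd.
\begin{enumerate}
\item[(i)] Every maximum scattered $\F_q$-linear set of $\mathrm{PG}(1,q^n)$ is of pseudoregulus type or of LP type.
\item[(ii)] Every $\F_q$-linear MRD-code in $\F_q^{n\times n}$ with minimum distance $n-1$ and left idealiser isomorphic to $\F_{q^n}$ is equivalent to a generalized Gabidulin code or to a generalized twisted Gabidulin code.
\end{enumerate}
\end{cor}

In particular, for $q\ge13$ the additional examples found for $n=6$ in \cite{CMZ,BLMT} have no analogue in any odd degree, whatever the characteristic.

\end{document}
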